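\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\eps{\varepsilon}\def\J{\mathcal J}\def\K{\mathcal K}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Kl}{Kl}\DeclareMathOperator{\lcm}{lcm}
\def\Pl{\mathrm{Pl}}

\title{The Secondary Term in the Orthogonality Relation for $\GL(n,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

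\begin{document}

\begin{abstract}
Goldfeld, Stade and Woodbury obtained an orthogonality relation for Hecke--Maass cusp forms on $\SL(n,\Z)$ whose error term saves $T^{n-1-\eps}$. They assumed the Ramanujan conjecture at infinity, a conjecture on Whittaker functions, and conjectural lower bounds for Rankin--Selberg L-functions. We remove all three hypotheses for every $n\ge3$ and show that the exponent $n-1$ is best possible: their error term contains an explicit secondary main term, which we isolate with a further power saving. The main tool is an amplified Kuznetsov formula, estimated in a range where Kloosterman sums contribute. It shows that the part of the spectrum on which the L-values are small has little harmonic weight.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\{\phi_j\}$ be an orthogonal basis of Hecke--Maass cusp forms for $\SL(n,\Z)$, with Langlands parameters $\alpha^{(j)}$, and put $\mathcal L_j=L(1,\Ad\phi_j)$. For $M=(m_1,\dots,m_{n-1})\in\Z_{>0}^{n-1}$, let $A_j(M)$ be the Fourier coefficient, normalized so that $A_j(m,1,\dots,1)$ is the Hecke eigenvalue $\lambda_j(m)$. We write
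\[ |M|=m_1m_2^2\cdots m_{n-1}^{n-1},\qquad N=\tfrac{n(n-1)}2 . \]

Zhou \cite{Zh} conjectured that the functions $j\mapsto A_j(M)$ are asymptotically orthonormal for the weights $\mathcal L_j^{-1}$. Such relations are due to Bruggeman \cite{Br} for $n=2$, to Blomer \cite{Bl1} and Goldfeld--Kontorovich \cite{GK2} for $n=3$, and to Goldfeld--Stade--Woodbury \cite{GSW1} for $n=4$ (see also Wong \cite{Wo}). For general $n$, Matz--Templier \cite{MT} and Finis--Matz \cite{FM} treat the unweighted average. Jana \cite{Ja} treats the weighted average in the conductor aspect, either keeping the continuous spectrum or removing it by a supercuspidal condition.

The closest result is the main theorem of \cite{GSW}. It has a main term of size $T^{\kappa+n-1}$ and an error term $O((\ell m)^{(n^2+13)/4}T^{\kappa+\eps})$, with $\kappa$ as below. It assumes temperedness at infinity and, for $n>5$, the Ishii--Stade conjecture and lower bounds for Rankin--Selberg L-functions on $\re s=1$. We determine, without hypotheses, what this error term consists of.

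\subsection{Test functions and the arithmetic factor}
On the hyperplane $t_1+\dots+t_n=0$ in $\R^n$ put
\[ d\Pl_n(t)=\prod_{j<k}(t_j-t_k)\tanh\tfrac{\pi(t_j-t_k)}2\,dt . \]

\begin{definition}[\bf The test function of \cite{GSW}]
For an integer $R\ge1$ let $\kappa=R\big(\binom{2n}n-2^n\big)$ and
\[ h_{T,R}(\alpha)=\Bigg|e^{(\alpha_1^2+\dots+\alpha_n^2)/T^2}\prod_{1\le\#I=\#J\le n-2}\Big(1+\frac{\alpha_I-\alpha_J}2\Big)^R\prod_{j\ne k}\frac{\Gamma\big(\frac{1+2R+\alpha_j-\alpha_k}4\big)^2}{\Gamma\big(\frac{1+\alpha_j-\alpha_k}2\big)}\Bigg|, \]
where $I,J\subseteq\{1,\dots,n\}$ and $\alpha_I=\sum_{i\in I}\alpha_i$.
\end{definition}

\begin{definition}[\bf Admissible functions]
A smooth symmetric function $H(t)$, depending on $T$, is \emph{admissible} if $\partial^\nu H\ll_\nu T^{-|\nu|/4}$ for all multi-indices $\nu$, and if on its support $\|t\|\le T$ and $\prod_{j<k}|t_j-t_k|\gg T^{N-3/4}$. We put
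\[ \mathcal I(H)=\int_\R\int H(\beta_1+t,\dots,\beta_{n-1}+t,-(n-1)t)\,d\Pl_{n-1}(\beta)\,dt . \]
\end{definition}

\begin{definition}[\bf The arithmetic factor]
Let $s_{M,p}$ be the Schur polynomial in $n$ variables for the partition $\lambda$ with $\lambda_i-\lambda_{i+1}=v_p(m_i)$ and $\lambda_n=0$. With Haar probability measure on the unitary group, put
\[ \mathfrak S(L,M)=\prod_p\int_{\mathrm U(n-1)}\big(s_{L,p}\overline{s_{M,p}}\big)(g\oplus\det g^{-1})\,\big|\det\big(1-p^{-1}\det(g)g\big)\big|^2\,dg . \]
\end{definition}

For $L=M=(1,\dots,1)$ this equals $\prod_p\sum_{j<n}p^{-2j}=\zeta(2)/\zeta(2n)$. In general $\mathfrak S(L,L)>0$ and $\mathfrak S(L,M)\ll(|L||M|)^\eps$.

\subsection{The main theorems}

\begin{theorem}\label{main}
Fix $n\ge3$ and $R\ge1$. There are constants $\mathfrak a=\mathfrak a(n)>0$ and $\mathfrak b=\mathfrak b(n,R)>0$ such that, for all $L,M$ and all $T\ge2$,
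\[ \sum_jA_j(L)\overline{A_j(M)}\,\frac{h_{T,R}(\alpha^{(j)})}{\mathcal L_j}
=\delta_{L,M}\,\mathfrak a\!\int h_{T,R}(it)\,d\Pl_n(t)-\mathfrak b\,\mathfrak S(L,M)\,T^\kappa+O\big((|L||M|)^2\,T^{\kappa-\frac1{15}+\eps}\big). \]
\end{theorem}

\begin{theorem}\label{general}
Fix $n\ge3$. There is a constant $\mathfrak a'=\mathfrak a'(n)>0$ such that, for admissible $H$ and all $L,M$,
\[ \sum_jA_j(L)\overline{A_j(M)}\,\frac{H(\im\alpha^{(j)})}{\mathcal L_j}
=\delta_{L,M}\,\mathfrak a\!\int H\,d\Pl_n-\mathfrak a'\,\mathfrak S(L,M)\,\mathcal I(H)+O\big((|L||M|)^2\,T^{N-\frac1{15}+\eps}\big). \]
\end{theorem}

\begin{remark}[\bf Comparison with \cite{GSW}]
The integral in Theorem \ref{main} is the main term of \cite[\S5]{GSW}. Thus their relation holds unconditionally with the smaller error $O((\ell m)^2T^\kappa)$. The conjectures that they assume are bypassed here, not proved.
\end{remark}

\begin{remark}[\bf Sharpness]
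The power $T^\kappa$ cannot be lowered, even off the diagonal. For $L=(p^n,1,\dots,1)$ and $M=(1,\dots,1)$, Pieri's rule shows that the factor of $\mathfrak S$ at $p$ is $(-p)^{2-n}(1-1/p)^2$. Hence $\sum_j\lambda_j(p^n)h_{T,R}(\alpha^{(j)})/\mathcal L_j$ is asymptotic to a nonzero multiple of $T^\kappa$. We do not claim that the exponent $1/15$ is optimal.
\end{remark}

\begin{proof}[Proof of Theorem \ref{general}]
If $|L||M|\le T^{2/45}$, subtract Theorem \ref{eis} from Proposition \ref{full}, summed over the parities. If $T^{2/45}<|L||M|\le T^{n-8/5}$, use Proposition \ref{eisbound} and \eqref{LRS} in place of Theorem \ref{eis}. In the remaining range every term is $O((|L||M|)^{1/2}T^{N+n-1+\eps})$ by \eqref{LRS} and \eqref{mass}. This suffices since $\frac32(n-\frac85)\ge n-1+\frac1{15}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $T_1=T^{1+\eps}$. By \eqref{mass} the range $\|\alpha\|>T_1/2$ is negligible. The form $\alpha_I-\alpha_J$ equals $\pm(\alpha_1-\alpha_2)$ for $2(2^{n-2}-1)$ pairs $(I,J)$. So for $\|\alpha\|\le T_1$ Stirling's formula gives
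\[ T^{N-\kappa}h_{T,R}(\alpha)\ll T^{O(\eps)}\Big(T^{-N}\prod_{j<k}(1+|\alpha_j-\alpha_k|)\Big)^{R2^{n-1}-1}. \]
Let $H(t)$ be $T^{N-\kappa}h_{T,R}(it)$ times smooth cutoffs in $\|t\|/T_1$ and in $T_1^{3/4-N}\prod|t_j-t_k|$. It is admissible for $T_1$. A non-tempered parameter has $\im\alpha_j=\im\alpha_k$ for some $j\ne k$, so it lies in the discarded region. As $\frac34(2^{n-1}-1)\ge n-\frac34$, we obtain
\[ T^{N-\kappa}h_{T,R}(\alpha)=H(\im\alpha)+O(T^{3/4-n+O(\eps)}). \]
By \eqref{LRS} and \eqref{mass}, this replacement costs $O((|L||M|)^{1/2}T^{\kappa-1/4+O(\eps)})$ in the sum and in the main term. Stirling's formula also gives $H(Tt)=h_\infty(t)+O(T^{-1+O(\eps)})$ for a fixed rapidly decreasing function $h_\infty$, positive almost everywhere. Hence $\mathcal I(H)=cT^N+O(T^{N-1+O(\eps)})$ with $c>0$, and Theorem \ref{general} gives the result.
\end{proof}

\subsection{Outline of the method}
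In the Kuznetsov formula an Eisenstein series $\pi$ is weighted by reciprocals of L-values on the line $\re s=1$. We show in \S\ref{sec:eis} that these weights are harmless unless $|\lambda_\pi(p)|^2$ is small on average over primes. This step is in the spirit of Sarnak \cite{Sa} and Brumley \cite{Bru}.

The exceptional $\pi$ are detected by the relation $A_\pi(p,1,\dots,1,p)=|\lambda_\pi(p)|^2-1$, as in Iwaniec's amplifier. An amplifier of length $D$ can save a factor $D$, so we need $D>T^{n-1}$. However, Kloosterman sums appear once $D>T^{n/2}$. The Weyl element with blocks $(1,n-2,1)$, which is prominent in \cite{Bl2,BM,ABN}, even produces a main term of its own. In \S\ref{sec:geo} we cancel that term by playing primes against products of two primes, and we bound all other terms.

\section{Preliminaries}

\subsection{Notation}
Throughout, $T$ is large and $\eps>0$ may change from line to line. Let $U$ be the upper triangular unipotent group, and put
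\[ \psi(u)=e\big(\textstyle\sum u_{i,i+1}\big),\qquad \psi_T(u)=e\big(T\sum u_{i,i+1}\big),\qquad\mathbf t=\diag(T^{n-1},\dots,T,1). \]
A tuple $y=(y_1,\dots,y_{n-1})$ also denotes $\diag(y_1\cdots y_{n-1},\dots,y_{n-1},1)$, and $\delta(y)=\prod y_i^{i(n-i)}$. We write $\psi_M(u)=\psi(MuM^{-1})$.

\subsection{The harmonic measure}
The generic spectrum of $\PGL(n,\Z)\backslash\PGL(n,\R)$ with $\SO(n)$-fixed vectors consists of the isobaric sums
\[ \pi=\pi_1\boxplus\dots\boxplus\pi_r,\qquad \pi_i=\phi_i|\det|^{it_i},\qquad\textstyle\sum n_it_i=0. \]
Here $\phi_i$ is a Hecke--Maass cusp form on $\GL(n_i)$, trivial if $n_i=1$. Call $\pi$ \emph{even} if $\pi_\infty$ is spherical and \emph{odd} if its twist by $\operatorname{sgn}\det$ is. All $\phi_i$ have the parity of $\pi$, and in odd degree only even forms occur. Define
\[ d\mu(\pi)=c_{n_1,\dots,n_r}\prod_iL(1,\Ad\phi_i)^{-1}\prod_{i<j}|L(1,\pi_i\times\tilde\pi_j)|^{-2}\,dt, \]
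with counting measure in the $\phi_i$. The positive constants come from the spectral decomposition, scaled so that $\phi_j$ has mass $\mathcal L_j^{-1}$.

The coefficient $A_\pi(M)$ is $\prod_ps_{M,p}$ evaluated at the Satake parameters. By \cite{LRS}, these parameters are at most $p^\theta$ in absolute value and $|\re\alpha_j|\le\theta$, where $\theta=\frac12-\frac1{n^2+1}$. Hence
\begin{equation}\label{LRS} A_\pi(M)\ll|M|^{1/2}. \end{equation}
The coefficients of $L(s,\pi\times\tilde\pi)$ are $\lambda_{\pi\times\tilde\pi}(k)=\sum_{j^n\cdot|M|=k}|A_\pi(M)|^2$. For $\|\alpha_\pi\|\le T$, Li's theorem \cite{Li} gives
\begin{equation}\label{Li}
\sum_k|\lambda_{\pi_i\times\tilde\pi_j}(k)|\,k^{-1-\eps}\ll T^\eps,\qquad L(1,\Ad\phi_i)\ll T^\eps .
\end{equation}

\subsection{Whittaker functions}
The Whittaker model of $\pi_\infty$ has the invariant norm $\|W\|^2=\int_{U_{n-1}\backslash\GL(n-1,\R)}|W|^2$ \cite{Ba}. Its $\SO(n)$-fixed vector $W_\alpha$ is a bounded function, and
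\[ d\nu_\alpha(y)=\|W_\alpha\|^{-2}\,|W_\alpha(y)|^2\det(y)\,\delta(y)^{-1}d^\times y \]
is a probability measure. For an integer $B\ge1$, Stade's formula \cite{St} gives
\begin{equation}\label{stade}
Q(\alpha):=\int\det(y)^{2B}d\nu_\alpha=c_B\prod_{j\ne k}\prod_{l=0}^{B-1}(1+2l+\alpha_j-\alpha_k)\asymp\prod_{j<k}(1+|\alpha_j-\alpha_k|)^{2B}.
\end{equation}

\begin{lemma}\label{whit}
Let $\|\alpha\|\le T$ and fix $X_1,\dots,X_j$ in the Lie algebra. Then:
\begin{enumerate}
\item[(a)] $\|\pi(X_1\cdots X_j)W_\alpha\|\ll T^j\|W_\alpha\|$, and likewise in the sup norm;
\item[(b)] $\int y_i^{2j}\,d\nu_\alpha\ll T^{2j}$;
\item[(c)] $\|W_\alpha\|\ll T^{O(1)}\sup|W_\alpha|$.
\end{enumerate}
\end{lemma}

\begin{proof}
A bi-$\SO(n)$-invariant bump of mass one and radius $c/T$, with $c$ small, acts on $W_\alpha$ by a scalar close to $1$. Differentiating the bump gives (a). For $k\in\mathrm O(n-1)$ we have $(2\pi y_i)^j|W_\alpha(yk)|=|\pi(\Ad(k^{-1})E_{i,i+1})^jW_\alpha(yk)|$, so (b) follows from (a). Now take $B=n$ in \eqref{stade}. By (b), the region where all $y_i\le T^2$ contributes $\gg1$. It also contributes at most $T^{O(1)}\sup|W_\alpha|^2/\|W_\alpha\|^2$, which proves (c).
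\end{proof}

\section{The Kuznetsov trace formula}

\subsection{The two sides of the formula}
For a monomial matrix $\omega$, let $\rho_k(\omega)$ be the absolute value of the product of the nonzero entries in its last $k$ rows. Put $\rho=\rho_1\cdots\rho_{n-1}$ and $\overline U_\omega=U\cap\omega^{-1}\,{}^tU\omega$. Call $\omega$ \emph{relevant} if it is block antidiagonal with scalar blocks. In that case $k\in[1,n-1]$ is a \emph{cut} if the lower left $k\times k$ corner is a union of blocks. The corresponding corner minor has absolute value $\rho_k(\omega)$ on all of $U\omega U$. Define
\begin{gather*}
\mathcal O_\psi(F,\omega)=\rho(\omega)\int_U\int_{\overline U_\omega}F(u\omega u')\psi(uu')\,du'du,\qquad
S(L,M;\omega)=\sum_{u\omega u'\in\mathcal X(\omega)}\overline{\psi_L(u)\psi_M(u')},
\end{gather*}
where $\mathcal X(\omega)=U(\Z)\backslash(\GL(n,\Z)\cap U\omega U)/\overline U_\omega(\Z)$. If this set is nonempty, the $\rho_k(\omega)$ are integers. It is the product of its $p$-adic analogues \cite{Ste}, and $\#\mathcal X(\omega)\ll\rho(\omega)^{1+\eps}$ \cite{DR}.

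For $F\in C_c^\infty(\PGL(n,\R))$ let $J_\pi(F)=\sum_W\pi(F)W(1)\overline{W(1)}$, summed over an orthonormal basis. The Kuznetsov formula (see \cite[\S2]{Ja} and \cite{Fr}) states that, for a constant $\mathfrak c>0$,
\begin{equation}\label{kuz}
\mathfrak c\int A_\pi(L)\overline{A_\pi(M)}J_\pi(F)\,d\mu(\pi)=\sum_{\omega:\ L\omega M^{-1}\text{ relevant}}\frac{S(L,M;\omega)}{\rho(\omega)}\,\mathcal O_\psi(F,L\omega M^{-1}).
\end{equation}
On the right, $\omega$ is taken modulo $\pm1$, and $L,M$ are scaled to determinant $1$. On the left, $\mu$ is extended to a positive measure on the whole generic spectrum. The explicit shape of $\mu$ given above follows from \cite{GMW,GSW2} (recalled in \cite[\S4.1]{GSW}) and Stade's formula. Outside \eqref{kuz}, $\pi$ always has an $\SO(n)$-fixed vector.

\subsection{A majorant}
Let $f_T\ge0$ be a bump of mass one at the identity, of radius $c/T$ with $c$ small. Regard $\Phi=T^{-N-n+1}f_T*f_T^*$ as a function on $\SL(n,\R)$. It is supported in $1+O(1/T)$, and its derivatives of order $j$ are $O(T^{N+j})$. Put $\J(\omega)=\mathcal O_{\psi_T}(\Phi,\omega)$, and let $\J^+(\omega)$ be the same integral without the character. Note that $\J^+(1)\ll1$.

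\begin{proposition}\label{major}
For $n\ge2$ and finitely many real numbers $a_L$,
\[ \int_{\|\alpha_\pi\|\le T}\Big|\sum_La_LA_\pi(L)\Big|^2d\mu\ll T^{N+n-1+\eps}\sum_{L,M}a_La_M\sum_\omega\frac{S(L,M;\omega)}{\rho(\omega)}\J(\mathbf t^{-1}L\omega M^{-1}\mathbf t), \]
where $\det\omega=1$ and $L\omega M^{-1}$ is relevant. In particular,
\begin{equation}\label{mass} \mu\{\|\alpha_\pi\|\le T\}\ll T^{N+n-1+\eps}. \end{equation}
\end{proposition}

\begin{proof}
Take $F(g)=(f_T*f_T^*)(\mathbf t^{-1}g\mathbf t)$ in \eqref{kuz}. Then every $J_\pi(F)$ is nonnegative, and $\mathcal O_\psi(F,\omega)=\delta(\mathbf t)T^{N+n-1}\J(\mathbf t^{-1}\omega\mathbf t)$. For $v$ as in Lemma \ref{howe}, the $\psi$-Whittaker function $v(\mathbf t^{-1}g\mathbf t)$ has squared norm $T^N\delta(\mathbf t)^{-1}\|v\|^2$. So $J_\pi(F)\gg\delta(\mathbf t)T^{-\eps}$ when $\|\alpha_\pi\|\le T$. For \eqref{mass} take $L=M=(1,\dots,1)$. A cut $k$ would give a corner minor of size at least $T^{k(n-k)}$, so only $\omega=1$ contributes.
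\end{proof}

\section{The main term}

\subsection{Orthogonality over the full spectrum}

\begin{proposition}\label{full}
Let $n\ge2$, let $H$ be admissible, and let $|L||M|\le T^{n-8/5}$. There is a constant $\mathfrak a_n>0$ such that, over the spectrum of either parity that occurs,
\[ \int H(\im\alpha_\pi)A_\pi(L)\overline{A_\pi(M)}\,d\mu=\delta_{L,M}\,\mathfrak a_n\int H\,d\Pl_n+O(T^{-1}). \]
\end{proposition}

\begin{proof}
Fix a small $\eps$, and take $B$ in \eqref{stade} large in terms of $\eps$. Convolve $H(t)/Q(it)$ with a fixed symmetric function whose Fourier transform is smooth, compactly supported, and equal to $1$ near $0$. By the Paley--Wiener theorem the result is the spherical transform $\hat f$ of a function $f$ supported in a fixed compact set. On the spectrum, for every $A$,
\[ \hat f(\alpha)=H(\im\alpha)/Q(\alpha)+O_A\big((T+\|\alpha\|)^{-A}\big). \]
For tempered $\alpha$ this follows from the derivative bounds. For non-tempered $\alpha$ it holds because $\im\alpha$ lies on a wall $t_j=t_k$, at distance $\gg T^{1/4}$ from the support of $H$. In the odd case multiply $f$ by $\operatorname{sgn}\det$.

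Apply \eqref{kuz} to $F(g)=f(y^{-1}gy)$, for $y$ in
\[ \mathcal Y=\{y:\ y_i\le T^{1+\eps}\text{ for all }i,\ \det y\ge T^{N-3/4-\eps}\}. \]
A cut $k$ gives a corner minor of size at least $(|L||M|)^{-(n-1)/n}\prod y_i^{e_i}$, where $e_i=\min(i,k,n-i,n-k)$. Since $e_i\le i$ and $\sum e_i=k(n-k)\ge n-1$, this is at least
\[ T^{-(n-9/5)}\,T^{n-7/4-O(\eps)}=T^{1/20-O(\eps)}. \]
So only $\omega=1$, with $L=M$, contributes. We have $J_\pi(F)=\hat f(\alpha)|W_\alpha(y)|^2/\|W_\alpha\|^2$. By Whittaker inversion \cite{GK1}, the identity term is a constant times the integral of the same expression against $d\Pl_n$. Integrating over $\mathcal Y$ gives
\[ \int\hat f\,Q_{\mathcal Y}\,A_\pi(L)\overline{A_\pi(M)}\,d\mu=\delta_{L,M}\,\mathfrak a_n\int\hat f\,Q_{\mathcal Y}\,d\Pl_n,\qquad Q_{\mathcal Y}(\alpha)=\int_{\mathcal Y}\det(y)^{2B}d\nu_\alpha . \]
We always have $0\le Q_{\mathcal Y}\le Q$. On the support of $H$ we have $Q\gg T^{2B(N-3/4)}$, so $Q_{\mathcal Y}/Q=1+O(T^{-2B\eps})$ by Lemma \ref{whit}(b). Now use \eqref{LRS} and \eqref{mass}.
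\end{proof}

\section{Bounding the amplified geometric side}\label{sec:geo}

\subsection{The amplifier}
In this section $n\ge4$, and
\[ Z=T^{1/15},\qquad D=T^{n-1}Z,\qquad C=D^2/T^n=T^{n-2}Z^2 . \]
Let $\mathcal B_P(\pi)\ge-1$ be the mean of $|\lambda_\pi(p)|^2-1$ over the primes $P<p\le2P$, and put
\[ \mathcal A(\pi)=\mathcal B_{\sqrt D}(\pi)\,\mathcal B_{2\sqrt D}(\pi)-\mathcal B_D(\pi)=\sum_da_dA_\pi(d,1,\dots,1,d). \]
The $d$ that occur are squarefree, lie in $[D,8D]$, and have all prime factors above $\sqrt D$. Moreover $a_d\ll T^\eps/D$ and $\sum a_d=0$.

\begin{theorem}\label{amp}
We have $\int_{\|\alpha_\pi\|\le T}\mathcal A(\pi)^2\,d\mu\ll T^{N-1/15+\eps}$.
\end{theorem}

Put $L_d=\diag(d,1,\dots,1,1/d)$ and $\omega^{d,d'}=\mathbf t^{-1}L_d\,\omega L_{d'}^{-1}\mathbf t$. By Proposition \ref{major} it suffices to prove
\begin{equation}\label{goal}
\sum_\omega\K(\omega)\ll\frac{T^\eps}D,\qquad\K(\omega)=\sum_{d,d':\ \omega^{d,d'}\text{ relevant}}a_da_{d'}\frac{S(L_d,L_{d'};\omega)}{\rho(\omega)}\J(\omega^{d,d'}).
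\end{equation}
The term $\omega=1$ forces $d=d'$ and satisfies this bound. Below, $c_k=\rho_k(\omega)$, the letter $\gamma$ denotes an integral matrix in $U\omega U$, and $g=u\omega^{d,d'}u'$ denotes a point in the support of $\Phi$. Thus
\begin{equation}\label{near} g=1+O(T^{-1}),\qquad g^*:=g^{-1}=2-g+O(T^{-2}). \end{equation}
Inversion exchanges the cuts $k$ and $n-k$. If $1$ and $n-1$ are both cuts, then relevance does not depend on $d,d'$, and $\omega^{d,d'}$ depends only on $X=dd'$. We then allow $X$ to be any real number $\asymp D^2$.

\subsection{The Weyl elements that contribute}

\begin{lemma}\label{cuts}
If $\omega\ne1$ contributes, then either its cuts are exactly $1$ and $n-1$, or they include $2$ and $n-2$ and nothing strictly between these. At a cut, $c_k\ll C$ if $k\in\{1,n-1\}$, and $c_k\ll Z^2$ if $k\in\{2,n-2\}$.
\end{lemma}

\begin{proof}
Let $\Delta_k(g)=\pm\Delta_{n-k}(g^*)$ be the $k$th corner minor. At a cut, \eqref{near} gives
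\[ c_kT^{k(n-k)}/(dd')=|\Delta_k(g)|\ll T^{-\min(k,n-k)}. \]
This proves the bounds on $c_k$ and excludes $3\le k\le n-3$.

Suppose that $n-2$ is a cut and $2$ is not, so that $n\ge5$. We claim that $\Delta_{n-2}(g)\ll T^{2-n}$. This gives $c_{n-2}\ll Z^2T^{4-n}$, which is impossible. If $1$ is not a cut, the corner is triangular with diagonal entries $g_{j+2,j}$, and the claim is clear. Otherwise put $x=g_{n1}$. For $2\le j\le n-2$, the number $g_{ij}-g_{i1}g_{nj}/x$ vanishes when $i\ge j+2$ and equals a fixed $z$ when $i=j+1$. Also $\Delta_{n-2}=\pm xz^{n-3}$. If $z\ll1/T$ we are done. If not, then $|g_{j+1,1}g_{nj}|\asymp|xz|$, and
\[ |x|^2|xz|^{n-3}\asymp|x|^2\prod_{j=2}^{n-2}|g_{j+1,1}g_{nj}|=\prod_{j=1}^{n-2}|g_{j+2,1}g_{nj}|\ll(|x|/T)^{n-2}. \]
This proves the claim.

If $n-1$ is the only cut, then $g_{32}=T\gamma_{32}$ with $\gamma_{32}\neq0$, contradicting \eqref{near}. The remaining cases follow by inversion.
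\end{proof}

\subsection{Bilinear forms in Kloosterman sums}

\begin{lemma}\label{bilinear}
Suppose $\omega$ is as in Lemma \ref{cuts}, with cuts at $1$ and $n-1$. Put
\[ q=\lcm\Big(\frac{c_1}{(c_1,c_2)},\frac{c_{n-1}}{(c_{n-1},c_{n-2})}\Big),\qquad
\mathcal S(t)=\Big|\sum_{d,d'}a_da_{d'}(dd')^{it}\frac{S(L_d,L_{d'};\omega)}{\rho(\omega)}\Big| . \]
Then $\mathcal S(t)\ll T^\eps(1/D+1/q)$, and $\int_{-\Omega}^\Omega\mathcal S(t)\,dt\ll T^\eps(\Omega/D+1/q)$ for $\Omega\ge1$.
\end{lemma}

\begin{proof}
For $\gamma=u\omega u'$, the summand depends on $d$ only through $e(-d(u_{12}+u_{n-1,n}))$, and similarly on $d'$ through $u'$. We have $u_{n-1,n}=\gamma_{n-1,1}/\gamma_{n1}$ and $u'_{12}=\gamma_{n2}/\gamma_{n1}$. The integer $\pm c_2$ is a $2\times2$ minor of $\gamma$ with column $(\gamma_{n-1,1},\gamma_{n1})$, and also one with row $(\gamma_{n1},\gamma_{n2})$. So both denominators are multiples of $c_1/(c_1,c_2)$. By inversion, those of $u_{12}$ and $u'_{n-1,n}$ are multiples of $c_{n-1}/(c_{n-1},c_{n-2})$.

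As in \cite{Ste}, diagonal matrices $a$ over $\Z_p^\times$ act on the local Kloosterman sets by $\gamma\mapsto a\gamma\,\omega^{-1}a^{-1}\omega$. This multiplies $u_{12}$ and $u_{n-1,n}$ by independent units, and likewise for $u'$. The mean of $e(h(u_{12}+u_{n-1,n}))$ over an orbit is therefore a product of two normalized Ramanujan sums, and is $\ll T^\eps(q,h)/q$.

Apply Cauchy--Schwarz in $\gamma$, open the squares, and use $\#\mathcal X(\omega)\ll\rho(\omega)^{1+\eps}$. This gives $\mathcal S(t)\ll T^\eps D^{-1}\sum_{|h|\le8D}(q,h)/q$, which is the first bound. For the second, integrate against a Fej\'er kernel of width $\Omega$. This gives a factor $\Omega$ and restricts to $h\ll D/\Omega$.
\end{proof}

\subsection{Elements with cuts at $2$ and $n-2$}

\begin{lemma}\label{vol}
For such a contributing $\omega$ we have $c_{n-2}=c_2$. With $Y=Z^2/c_2$, we have $\J^+(\omega^{d,d'})\ll T^{4-2n+\eps}Y^{5/2}$ if $n-1$ is a cut. Otherwise this holds with an extra factor $T$.
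\end{lemma}

\begin{proof}
Put $m=n-4$. In blocks of sizes $2,m,2$, write
\[ g=\begin{pmatrix}1&*&*\\&1&\mathbf r\\&&1\end{pmatrix}\begin{pmatrix}&&\mathbf x'^{-1}\\&zu_0&\\\mathbf x&&\end{pmatrix}\begin{pmatrix}1&\mathbf x^{-1}\mathbf s&\mathbf x^{-1}\mathbf s'\\&1&\mathbf p\\&&1\end{pmatrix}
=\begin{pmatrix}*&*&*\\\mathbf{rx}&zu_0+\mathbf{rs}&zu_0\mathbf p+\mathbf{rs}'\\\mathbf x&\mathbf s&\mathbf s'\end{pmatrix}, \]
with $u_0$ upper triangular unipotent. Here $\mathbf x'$ is the lower left block of $g^*$, so $\mathbf x'=-\mathbf x+O(T^{-2})$. Also $\Delta:=|\det\mathbf x|\asymp T^{-2}Y^{-1}$, whence $\mathbf r\ll Y$. If $m>0$, then $z=1+O(Y/T)$, while $z$ is rational with $|z|^m=c_{n-2}/c_2$. Its denominator is at most $c_2$, and $c_2Y/T=Z^2/T\to0$. So $z=1$.

The starred entries of the first factor, together with $\mathbf p,u_0,\mathbf s'$, are $N+2$ variables. Given the others, they are confined to a set of volume $O(T^{-N-2})$.

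Next let $r_i$ be the rows of $\mathbf r$ and $s_j$ the columns of $\mathbf s$. Consecutive terms of the chain $r_1,s_1,r_2,\dots,r_m,s_m$ have scalar product $O(1/T)$. On a disc of radius $T^{O(1)}$ in $\R^2$, the integral operator with kernel $\mathbf 1_{|rs|\ll1/T}$ has norm $O(T^{-1}\log T)$, by Schur's test with the weight $|s|^{-1}$. The ends $r_1$ and $s_m$ lie in sets of areas $O(Y)$ and $O(T^{-2})$. So $(\mathbf r,\mathbf s)$ lies in a set of volume $O(T^{-2m+\eps}Y^{1/2})$.

The variables $\mathbf s,\mathbf s'$ carry the Jacobian $\Delta^{-m-2}$, and $\rho=\rho_1\rho_{n-1}\Delta^{m+1}$ at $\omega^{d,d'}$. Therefore
\[ \J^+\ll T^{-2m+\eps}\,Y^{3/2}\,VV', \]
where $V$ and $V'$ are the volumes in $\mathbf x$ and in $\mathbf x'$ (given $\mathbf x$), multiplied by $\rho_1$ and $\rho_{n-1}$.

Write either matrix as $\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)$. If the corresponding cut is absent, only $b$ varies and the measure is $db$. This gives $V\ll T^{-1}$, respectively $V'\ll T^{-2}$. If it is present, then $c$ and $ae-bc=\pm\Delta$ are fixed, and the measure is $da\,de/|c|=da\,db/|a|=db\,de/|e|$. For $\mathbf x$, the condition $ae=\pm\Delta+O(|c|/T)$ gives $V\ll T^{-1+\eps}$. For $\mathbf x'$, the entries lie in intervals of length $O(T^{-2})$ and $\max(|a|,|c|,|e|)\gg T\Delta$. So $V'\ll T^{-3}Y$.
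\end{proof}

\begin{proposition}\label{type2}
These $\omega$ contribute $O(T^\eps/D)$ to \eqref{goal}.
\end{proposition}

\begin{proof}
Suppose $1$ is not a cut. Then $\gamma_{n-1,1}\gamma_{n2}=\pm c_2\ll Z^2$, and relevance says that $\gamma_{n-1,1}/d'=\gamma_{n2}/d$. As $dd'$ has no small prime factors, $d=d'$. The same holds if $n-1$ is not a cut. For each $c_2$ there are $O(C)$ such $\omega$. Their total is $\ll D^{-1}CZ^5T^{5-2n+\eps}\le T^\eps/D$.

Now let $1$ and $n-1$ be cuts. Then $|g_{n1}|=c_1T^{n-1}/X$ and $|g^*_{n1}|=c_{n-1}T^{n-1}/X$, so \eqref{near} gives $|c_1-c_{n-1}|\ll C/T$. Replacing $X$ by $\lambda^2X$ conjugates $\omega^{d,d'}$ by $L_\lambda$. Conjugate $u$ and $u'$ in the integral likewise, and differentiate at $\lambda=1$. The derivative of $\Phi(L_\lambda gL_\lambda^{-1})$ is $O(T^N)$. That of the phase is
\[ T(u_{n-1,n}+u'_{n-1,n}+u'_{12}+u_{12})=T\Big(\frac{g_{n-1,1}+g_{n2}}{g_{n1}}-\frac{g^*_{n-1,1}+g^*_{n2}}{g^*_{n1}}\Big)\ll\Omega:=\frac{C^2}{c_1c_{n-1}}, \]
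again by \eqref{near}. Let $J$ be the bound of Lemma \ref{vol}, whose proof used only the size and support of $\Phi$. Then $\J\ll J$ and $X\partial_X\J\ll\Omega J$.

After a smooth cutoff to $X\asymp D^2$, the Mellin transform of $\J$ in $X$ therefore satisfies $\int|\hat\J(it)|^2(1+t^2/\Omega^2)\,dt\ll J^2$. Mellin inversion, Cauchy--Schwarz and Lemma \ref{bilinear} give
\[ \K(\omega)\ll T^\eps J\Big(\frac1D+\frac1q\Big)^{1/2}\Big(\frac\Omega D+\frac1q\Big)^{1/2}\ll T^\eps J\Big(\frac{\Omega^{1/2}}D+\frac{\Omega^{1/2}}{(qD)^{1/2}}+\frac1q\Big). \]
Here $q\ge\lcm(c_1,c_{n-1})/c_2$. Sum over $c_1,c_{n-1},c_2$, using $|c_1-c_{n-1}|\ll C/T$ in the first term. The total is
\[ \ll T^{4-2n+\eps}Z^5\Big(\frac{C^2}{TD}+\frac C{\sqrt D}+1\Big)=\frac{T^\eps}D\Big(\frac{Z^9}T+\frac{Z^{15/2}}{T^{(n-3)/2}}+\frac{Z^6}{T^{n-3}}\Big)\ll\frac{T^\eps}D.\qedhere \]
\end{proof}

\subsection{Local integrals for the blocks $(1,n-2,1)$}
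We use one system of coordinates over all local fields. Let $\omega(x,z)\in\SL(n)$ have lower left entry $x$ and middle block $zI_{n-2}$. An element $u'\in\overline U_\omega$ is given by its first row $(1,\zeta_2,\dots,\zeta_n)$ and its last column $(\zeta_n,\eta_2,\dots,\eta_{n-1},1)$. Put $\zeta_1=\eta_n=1$.

Row $i$ of $\omega u'$ is $z(e_i+\eta_ie_n)$ for $1<i<n$, and row $n$ is $x\zeta$. For $1\le k<n$, the nonzero maximal minors of rows $k+1,\dots,n$ are therefore the principal one,
\[ \sigma_k=xz^{n-1-k}\Big(\zeta_n-\sum_{k<i<n}\eta_i\zeta_i\Big), \]
and $\pm xz^{n-1-k}\eta_i\zeta_j$ for $j\le k<i$. Put $\sigma_0=\sigma_n=1$ and $\tau_k=z\sigma_k-\sigma_{k-1}$ for $1\le k\le n$. Then $\tau_k=xz^{n-k}\eta_k\zeta_k$ for $1<k<n$. Define
\[ v_1=\tau_1\zeta_2/z,\qquad v_k=xz^{n-1-k}\eta_k\zeta_{k+1}\quad(1<k<n-1),\qquad v_{n-1}=-\tau_n\eta_{n-1}. \]

Write $\omega u'=u_0b$, with $u_0\in U$ and $b$ lower triangular. The entry $(u_0)_{k,k+1}$ is the minor on rows $k,k+2,\dots,n$ and columns $k+1,\dots,n$, divided by $\sigma_k$. In the three cases above it equals $\zeta_2/(z\sigma_1)$, $-v_k/\sigma_k$ and $z\eta_{n-1}/\sigma_{n-1}$. Hence
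\begin{equation}\label{coords}
\begin{gathered}
(u'-u_0)_{k,k+1}=\frac{v_k}{\sigma_k},\qquad x=-z^{1-n}\frac{\tau_1\cdots\tau_n}{v_1\cdots v_{n-1}},\\
\rho(\omega)\,du'\,\frac{dx}{|x|}=\prod_{k=1}^{n-1}d\sigma_k\,\frac{dv_k}{|v_k|}.
\end{gathered}
\end{equation}
For the last formula, first replace $\zeta_n,\eta_{n-1},\dots,\eta_2$ by $\sigma_{n-1},\dots,\sigma_1$. This gives $\rho\,du'=d\sigma\prod_{1<k<n}d\zeta_k/|\zeta_k|$. For fixed $\sigma$, the map $(\zeta_2,\dots,\zeta_{n-1},x)\mapsto v$ is an invertible monomial map.

We also record that $b_{ii}=\sigma_{i-1}/\sigma_i$, that $b_{nj}=x\zeta_j$, and that $b_{ij}=-xz^{n-i}\eta_i\zeta_j/\sigma_i$ for $j<i<n$. For fixed $\sigma$, these are monomials in $v$.

If $|z|\asymp1$, any $n-1$ of the $\tau_k$ serve as coordinates for $\sigma$, with Jacobian $\asymp1$. If $|\tau_l|$ is the largest, then
\begin{equation}\label{holder} \prod_k|\tau_k|^{-2/3}\le\prod_{k\ne l}|\tau_k|^{-2n/(3n-3)}. \end{equation}
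The right side is locally integrable, since $n\ge4$. From now on $\vartheta=1/(2n)$, so that $\vartheta\le1/8$ and $(n-1)(\frac12-\vartheta)\ge9/8$.

\begin{lemma}[\bf The real place]\label{real}
The function $\J(x,z):=\J(\omega(x,z))$ vanishes unless $x\ll1/T$ and $|x||z-1|^{n-2}\ll T^{1-n}$. For $x>0$ we have $\J(\pm x,z)=\frac1{2\pi i}\int\hat\J_\pm(s,z)(Tx)^{-s}ds$, where $\hat\J_\pm$ is holomorphic on $-\vartheta\le\re s\le1$ and
\[ \hat\J_\pm(s,z)\ll T^{1-n}(1+|s|)^{-9/8}\Big(\frac{1+|z|}{1+T|z-1|}\Big)^{1/2}. \]
\end{lemma}

\begin{proof}
We have $\J=\rho\int\Psi(b)\,e(T\sum v_k/\sigma_k)\,du'$, where $\Psi(b)=\int_U\Phi(ub)\psi_T(u)\,du$. The function $\Psi$ is supported on $b=1+O(1/T)$. It is bounded, together with all its logarithmic derivatives in $v$. On its support $\sigma_k=1+O(1/T)$, so $|\tau_k|\asymp|z-1|$ once $T|z-1|$ is large. The identity $\prod_kb_{k+1,k}=\pm x\prod_{1<k<n}\tau_k/\sigma_k$ now gives the first claim.

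Compute the Mellin transform by \eqref{coords}, after splitting $x$ and the $v_k$ by sign and smoothly into dyadic ranges $T|v_k|\asymp\Lambda_k$. Van der Corput's lemma gives $\int_Iy^{it}e(\Lambda y)\,dy\ll(1+|t|+|\Lambda|)^{-1/2}$ for intervals $I\subset[1/2,2]$. Since $Tx\ll1$, partial integration shows that for fixed $\sigma$ a dyadic box contributes
\[ \ll|Tx|^{-\vartheta}\prod_k(1+|s|+\Lambda_k)^{-1/2}\asymp|z|^{(n-1)\vartheta}\prod_{k=1}^n|T\tau_k|^{-\vartheta}\prod_{k=1}^{n-1}\frac{\Lambda_k^\vartheta}{(1+|s|+\Lambda_k)^{1/2}}. \]
The last product sums over $\Lambda_k\in2^{\Z}$ to $O((1+|s|)^{-9/8})$. The integral of $\prod|T\tau_k|^{-\vartheta}$ over $\sigma$ is $O(T^{1-n}(1+T|z-1|)^{-1/2})$; when $T|z-1|\ll1$, this uses \eqref{holder}. The sums also converge with $\vartheta$ slightly enlarged, which gives holomorphy on the closed strip.
\end{proof}

Now let $z=1$, let $p$ be prime, and let $\psi_p$ be the unramified local character. The normalized local Kloosterman sum is
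\[ \Kl_p(x)=|x|_p^{n-1}\int\psi_p(u')\overline{\psi_p(u_1)}\,du', \]
taken over $u'\in\overline U_\omega(\Q_p)$ with $\omega(x,1)u'\in u_1\SL(n,\Z_p)$ for some $u_1\in U(\Q_p)$. It equals $1$ on units. For a character $\chi$ of $\Z_p^\times$, let $k_p(e,\chi)$ be the mean of $\Kl_p(p^ey)\bar\chi(y)$ over units $y$.

\begin{lemma}[\bf The finite places]\label{padic}
The following hold uniformly in $p$.
\begin{enumerate}
\item[(a)] $k_p(e,1)\ll p^{-2e/3}$.
\item[(b)] If $\chi$ has conductor $p^m>1$, then $k_p(e,\chi)=0$ for $e<m(n-1)$, and $\sum_e|k_p(e,\chi)|p^{e\vartheta}\ll p^{-9m/8}$.
\item[(c)] If $v_p(x)=1$, then $\Kl_p(x)=1/p+O(1/p^2)$ (compare \cite{BM}).
\item[(d)] If $p\,\|\,c$, the factor at $p$ of $|c|^{1-n}S(L_d,L_{d'};\omega(c,1))$ is $O(1)$. It is $O(1/p)$ unless $p\mid(d,d')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The domain of integration is given by $\max(|\sigma_k|,|x\eta_i\zeta_j|:j\le k<i)=1$ for all $k$. So it depends only on $\sigma$ and the $|v_k|$. Modulo $\Z_p$, the entry $(u_1)_{k,k+1}$ is the ratio of the minors on rows $k,k+2,\dots,n$ and on rows $k+1,\dots,n$, in any columns for which the latter is a unit. If $\sigma_k$ is a unit, the $k$th phase is therefore $v_k/\sigma_k$.

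Otherwise some $x\eta_i\zeta_j$ with $j\le k<i$ is a unit. Then
\[ x\eta_k\zeta_{k+1}=\frac{(x\eta_k\zeta_j)(x\eta_i\zeta_{k+1})}{x\eta_i\zeta_j} \]
is integral if $1<k<n-1$. Similarly $\zeta_2$ is integral if $k=1$, and $\eta_{n-1}$ is integral if $k=n-1$. Outside the columns $k+1,\dots,n$, each minor on rows $k,k+2,\dots,n$ is up to sign $0$, $1$, $\sigma_{k+1}-\tau_k$, or $x\eta_{i'}\zeta_{j'}$ with $j'<i'$. All of these are integral. So both $v_k$ and the $k$th phase are integral.

Thus the integrand is always $\prod\psi_p(\epsilon_kv_k)$, with units $\epsilon_k$ depending only on $\sigma$. Use \eqref{coords} and integrate over the shells $|v_k|=p^{m_k}$. For trivial $\chi$, a shell gives $1-1/p$, $-1/p$ or $0$, according as $m_k\le0$, $m_k=1$ or $m_k\ge2$. For conductor $p^m>1$, it gives $0$ unless $m_k=m$, and then a Gauss sum of modulus $p^{-m/2}$. Since $p^e=\prod|v_k|/\prod|\tau_k|$, parts (a) and (b) follow from \eqref{holder}.

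For (c), put $\xi_i=x\eta_i$ and $\xi'_i=x\zeta_i$ for $1<i<n$, together with
\[ \xi'_n=-\tau_n=x\zeta_n-1,\qquad\xi_1=\tau_1=\xi'_n-\sum_{1<i<n}\xi_i\xi'_i/x. \]
All of these are integral, $v_k=\xi_k\xi'_{k+1}/x$, and the measure is $p^{n-2}d\xi_2\cdots d\xi_{n-1}d\xi'_2\cdots d\xi'_n$. Let $i$ be the largest index with $\xi_i$ a unit, or $0$ if there is none. Let $j$ be the least index with $\xi'_j$ a unit, or $n+1$ if there is none.

The domain is given by $i<j$ and the condition that the $\sigma_k$ with $i\le k<j$ be units. These $\sigma_k$ are congruent modulo $p$. So the condition is automatic if $i=0$ or $j=n+1$, and otherwise excludes one residue class of $\xi'_n$. Counting congruences, we find:
\begin{itemize}
\item The $n-1$ strata with $j=i+1$ each have mass $1+O(1/p)$. Only the $i$th phase is nonintegral there. Multiplying $v_i$ by a unit, and another $v_k$ by its inverse, shows that the character has mean $-1/(p-1)$.
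\item The $n$ strata with $j=i+2$ each have mass $1/p+O(1/p^2)$ and trivial character.
\item The other strata have total mass $O(1/p^2)$.
\end{itemize}
This proves (c).

For (d), the case $p\nmid dd'$ is (c) with $x=c/(dd')$. In general take $x=c$. The only change is that the first and last phases become $\zeta_2(d'-d/\sigma_1)$ and $\eta_{n-1}(d'-d/\sigma_{n-1})$, when these $\sigma_k$ are units. Suppose $p$ divides exactly one of $d,d'$. On a stratum with $j=i+1$, the $i$th phase still has absolute value $p$ and the others are integral. So the same count gives $O(1/p)$. The total mass is always $O(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{amp}}
By Lemma \ref{cuts} and Proposition \ref{type2}, it remains to sum $\K(\omega)$ over the matrices $\omega=\omega(x,z)$. For these, $\omega^{d,d'}=\omega(xT^{n-1}/X,z)$.

\smallskip\noindent\emph{The terms with $z\ne1$.}
Write $z=r'/r$ in lowest terms, with $r\ge1$. Integrality gives $c_1=cr^{n-2}$ and $c_{n-1}=c|r'|^{n-2}$ for an integer $c\geq1$, so $q=r|r'|$ in Lemma \ref{bilinear}. By Lemma \ref{real}, we have $r\ll TZ$ and $c|r'-r|^{n-2}\ll Z^2$. So there are $O(Z^2)$ pairs $(c,r'-r)$. Also $(1+|z|)/|z-1|\le3r$. Apply Lemmas \ref{real} and \ref{bilinear} on the line $\re s=0$. The total is
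\[ \ll T^{1-n+\eps}\sum_{c,\,r'-r}\ \sum_{r\ll TZ}\Big(\frac rT\Big)^{1/2}\Big(\frac1D+\frac1{r|r'|}\Big)\ll T^{1-n+\eps}Z^2T^{-1/2}\ll\frac{T^\eps}D . \]

\smallskip\noindent\emph{The terms with $z=1$.}
Here $x=c$ is a nonzero integer with $c\ll C$. If $(c,X)=1$, then
\begin{equation}\label{model}
|c|^{1-n}S(L_d,L_{d'};\omega(c,1))=\prod_{p\mid c}\Kl_p(c/X)=\sum_\chi k(c,\chi)\bar\chi(X).
\end{equation}
The last sum is the Fourier expansion in $X$, and it defines $k(c,\chi)$. By Lemma \ref{padic}(b), it runs over primitive characters whose conductor $r$ satisfies $r^{n-1}\mid c$. We have $k(-c,\chi)=\chi(-1)k(c,\chi)$. The series $\mathcal Z(s,\chi)=\sum_{c\ge1}k(c,\chi)c^{-s}$ has Euler factors $\sum_ek_p(e,\chi_p)\chi^{(p)}(p)^ep^{-es}$, where $\chi_p$ and $\chi^{(p)}$ are the $p$-part and the prime-to-$p$ part of $\chi$.

Let $\re s\ge-\vartheta$. By Lemma \ref{padic}, the factor at $p\nmid r$ is $(1-\chi(p)p^{-1-s})^{-1}(1+O(p^{-13/12}))$. So $\mathcal Z(s,\chi)$ is $L(1+s,\chi)$ times a holomorphic function of size $O(r^{-9/8+\eps})$. Similarly $\sum_{c\ll C}|k(c,\chi)|\ll T^\eps r^{-9/8}$.

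We may use the right side of \eqref{model} even when $(c,X)>1$. Indeed $|c|<D$, so $c$ contains only one prime $p\mid X$, to the first power. By Lemma \ref{padic}(c,d), the two factors at $p$ differ by $O(D^{-1/2}+\mathbf 1_{(d,d')>1})$. We have $\sum_{(d,d')>1}|a_da_{d'}|\ll T^\eps D^{-1/2}$, and $\J(x,1)\ll T^{1-n}$ by Lemma \ref{real}. As $r\ll C^{1/3}$, the error is
\[ \ll T^{1-n+\eps}D^{-1/2}\sum_{c\ll C}\sum_\chi|k(c,\chi)|\ll T^{1-n+\eps}D^{-1/2}C^{1/3}\ll T^\eps/D . \]

What remains is
\[ \sum_{r\le D}\ \sideset{}{^*}\sum_{\chi\bmod r}\ \sum_\pm\frac{\chi(\pm1)}{2\pi i}\int_{\re s=1}\hat\J_\pm(s,1)\,\mathcal Z(s,\chi)\,C^s\Big(\sum_da_d\bar\chi(d)(d/D)^s\Big)^2ds . \]
Move the contour to $\re s=-\vartheta$. The only possible pole is at $s=0$ for trivial $\chi$, and it is cancelled because $\sum a_d=0$. On the new line, convexity gives $L(1+s,\chi)\ll(r(1+|s|))^{1/16+\eps}$. Orthogonality of characters bounds the sum over $\chi\bmod r$ of the squared $d$-sums by $O((r+D)\sum a_d^2)=O(T^\eps)$. Since $\frac98-\frac1{16}>1$, the sum over $r$ and the integral over $s$ both converge. The total is
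\[ \ll T^{1-n+\eps}C^{-\vartheta}\le T^{1-n-1/4+\eps}\le T^\eps/D. \]
This proves \eqref{goal}. \qed

\section{The Eisenstein spectrum}\label{sec:eis}

\subsection{Small L-values force small Hecke eigenvalues}
Apart from a set of measure zero, the constituents $\pi_i$ of $\pi$ are distinct. We assume this, and put
\[ R_i=\operatorname*{Res}_{s=1}L(s,\pi_i\times\tilde\pi)=L(1,\Ad\phi_i)\prod_{j\ne i}L(1,\pi_i\times\tilde\pi_j). \]

\begin{lemma}\label{dich}
Suppose $\|\alpha_\pi\|\le T$ and $\mathcal B_P(\pi)\ge-1/2$ for some $P\in[T,T^n]$. Then $\max_i|R_i|\gg_\eps T^{-\eps}$.
\end{lemma}

\begin{proof}
Fix $\eps$ and suppose that all $|R_i|\le\varrho=T^{-\eps}$. The poles of $G_i(s)=L(s,\pi_i\times\tilde\pi)$ are simple. They lie at the points $1+i\tau$ for which some $\pi_j$ equals $\pi_i|\det|^{i\tau}$, and the residue there is $R_j$. Subtract the polar parts. By \eqref{Li}, the functional equation and Phragm\'en--Lindel\"of, what remains is at most $T^{o(1)}$ for $|\re s-1|\le\varrho$ and $\im s\ll T$.

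Hence $L(s,\pi\times\tilde\pi)=\prod G_i(s)$ is at most $T^{o(1)}$ on the boundary of the union of the discs of radius $\varrho$ about all these poles. This boundary has length $O(\varrho)$. Take $X=P^l$ with $l$ fixed. A contour shift to $\re s=1/2$ gives
\[ \sum_k\lambda_{\pi\times\tilde\pi}(k)e^{-k/X}\ll\varrho\,T^{o(1)}X+T^{O_n(1)}X^{1/2}. \]

On the other hand, $\sum_{P<p\le2P}|\lambda_\pi(p)|^2\gg P/\log P$, and each term is $O(P^{2\theta})$ with $2\theta<1$. So products of $l$ distinct such primes contribute $\gg X(\log P)^{-l}$ to the left side. For $l$ large in terms of $n$, and $T$ large, this is a contradiction.
\end{proof}

For $n\ge4$, let $\mathcal N$ be the set of $\pi$ with $\|\alpha_\pi\|\le T$ and $\mathcal B_P(\pi)<-1/2$ for each $P\in\{\sqrt D,2\sqrt D,D\}$. On $\mathcal N$ we have $\mathcal A\ge3/4$, so Theorem \ref{amp} gives
\begin{equation}\label{exc} \mu(\mathcal N)\ll T^{N-1/15+\eps}. \end{equation}
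By Lemma \ref{dich} and \eqref{Li}, every other $\pi$ with $\|\alpha_\pi\|\le T$ has a constituent $\pi_i$ with
\begin{equation}\label{good} \prod_{j\ne i}|L(1,\pi_i\times\tilde\pi_j)|\gg T^{-\eps}. \end{equation}
For $n\le3$ take $\mathcal N=\emptyset$. Then \eqref{good} follows from the classical lower bounds for $\zeta$ and for $\GL(2)$ L-functions, which have no Siegel zeros \cite{HR}.

\begin{proposition}\label{eisbound}
For $n\ge2$, the Eisenstein series with $\|\alpha_\pi\|\le T$ have measure $O(T^{N+\eps})$. For $n\ge3$, those not of type $(n-1,1)$ have measure $O(T^{N-1/15+\eps})$.
\end{proposition}

\begin{proof}
By \eqref{exc} we may assume \eqref{good}. Put $k=n_i$ and write $\pi=\phi|\det|^{i\tau/k}\boxplus\pi'|\det|^{-i\tau/(n-k)}$, with $\phi=\phi_i$. Then $d\mu(\pi)\ll T^\eps d\mu(\phi)\,d\mu(\pi')\,d\tau$. By \eqref{mass} in degrees $k$ and $n-k$, these $\pi$ have measure $O(T^{N+n-1-k(n-k)+\eps})$. This proves the first claim.

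If $2\le k\le n-2$, the bound is $O(T^{N-1+\eps})$. If $k=n-1$, the type is $(n-1,1)$. If $k=1$ and the type is not $(n-1,1)$, then $\pi'$ is Eisenstein, and the first claim in degree $n-1$ saves a further factor $T^{n-2}$.
\end{proof}

\subsection{The secondary term}

\begin{theorem}\label{eis}
Let $n\ge3$, let $H$ be admissible, and let $|L||M|\le T^{2/45}$. With $\mathfrak a'=c_{n-1,1}\,\mathfrak a_{n-1}$,
\[ \int_{\mathrm{Eis}}H(\im\alpha_\pi)A_\pi(L)\overline{A_\pi(M)}\,d\mu=\mathfrak a'\,\mathfrak S(L,M)\,\mathcal I(H)+O\big((|L||M|)^{1/2}T^{N-1/15+\eps}\big). \]
\end{theorem}

\begin{proof}
By Proposition \ref{eisbound} we need only consider $\pi=\phi|\det|^{it}\boxplus|\cdot|^{-i(n-1)t}$, where $\phi$ is an even cusp form on $\GL(n-1)$. For these, $d\mu(\pi)=c_{n-1,1}|L(1+int,\phi)|^{-2}d\mu(\phi)\,dt$.

\smallskip\noindent\emph{Step 1: removing the L-value.}
Put $Y=T^{2/15}$, and let $\mathcal D$ be the Dirichlet series of $1/L(1+int,\phi)$ truncated at $k\le Y$. The coefficients of $L(s,\phi)^{\pm1}$ are bounded by $\lambda_{\phi\times\tilde\phi}(k)^{1/2}$. So $\mathcal D\ll T^\eps$ by \eqref{Li}. For $|t|\le T$, we may replace $L(1+int,\phi)$ by a smoothed sum of length $T^{O(1)}$, with error $O(1/T)$. Then $L\mathcal D-1=\sum_{k>Y}b_kk^{-1-int}+O(T^{\eps-1})$, where $\sum|b_k|^2/k\ll T^\eps$. The Montgomery--Vaughan mean value theorem gives
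\[ \int_{-T}^T|L\mathcal D-1|^2dt\ll T^\eps+\sum_{k>Y}(T+k)\frac{|b_k|^2}{k^2}\ll\frac{T^{1+\eps}}Y . \]
Outside $\mathcal N$, \eqref{good} gives $|L|^{-2}-|\mathcal D|^2\ll T^\eps|L\mathcal D-1|$. On $\mathcal N$ we have $|\mathcal D|^2\ll T^\eps|L|^{-2}$, because $L\ll T^\eps$. By \eqref{LRS}, \eqref{mass} and \eqref{exc}, we may therefore replace $|L|^{-2}$ by $|\mathcal D|^2$ everywhere, within the stated error.

\smallskip\noindent\emph{Step 2: expansion in characters.}
Let $g_p$ be the Satake class of $\phi|\det|^{it}$. That of $\pi$ is $g_p\oplus\det g_p^{-1}$, and the Euler factor of $1/L$ is $\det(1-p^{-1}\det(g_p)g_p)$. Expand in irreducible characters of $\prod_p\mathrm U(n-1)$:
\[ A_\pi(L)\,\mathcal D=\sum_{L',r}b_L(L',r)\,A_\phi(L')\,(|L'|r^{n-1})^{-it}. \]
Here $r\in\Q_{>0}$ records the twist by $\prod\det(g_p)^{v_p(r)}$.

Let $\lambda$ be the partition attached to $L$ at $p$. By branching and Pieri's rule, the $k$th term of $\mathcal D$ produces characters $s_{\nu'}\det^{\,v_p(k)-|\lambda|+|\nu|}$, where $\nu\subseteq\lambda$ and $|\nu'|=|\nu|+v_p(k)$. Since $\nu'_{n-1}\le|\nu'|/2$, the numerator of $r$ is at most $Y^{3/2}|L|$ and its denominator is at most $|L|$. Also $|L'|\le Y|L|$. Counting dimensions gives $\sum|b_L|\ll T^\eps$. The same statements hold for $M$.

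\smallskip\noindent\emph{Step 3: orthogonality in degree $n-1$.}
For fixed $t$, the function $\beta\mapsto H(\beta+t,-(n-1)t)$ is admissible in degree $n-1$, and $|L'||M'|\le T^{1/3}$. By Proposition \ref{eisbound} and \eqref{LRS}, adding the even Eisenstein series of degree $n-1$ costs $O(Y(|L||M|)^{1/2}T^{N-(n-2)+\eps})$. Proposition \ref{full} then leaves only the terms with $L'=M'$.

If the two twists $r,r'$ differ, then $|\log(r/r')|\gg(Y^{3/2}|L||M|)^{-1}\ge T^{-11/45}$. As $11/45<1/4$, repeated integration by parts in $t$ makes such terms negligible. What remains is $\mathfrak a'\,\mathcal I(H)\sum b_L\overline{b_M}$.

By Parseval, $\sum b_L\overline{b_M}$ is the integral defining $\mathfrak S(L,M)$, with the Euler product replaced by $\mathcal D$. The omitted terms of that product are orthogonal on $\prod_p\mathrm U(n-1)$, and their sum has norm at most $(\sum_{k>Y}k^{-2})^{1/2}$. Hence $\sum b_L\overline{b_M}=\mathfrak S(L,M)+O(T^\eps Y^{-1/2})$. Since $\mathcal I(H)\ll T^N$, the theorem follows.
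\end{proof}

\appendix
\section{An auxiliary result}

\subsection{A localized Whittaker vector}
The following is an archimedean analogue of a Howe vector. Vectors of this kind are constructed by Nelson \cite{Ne} and are used with the Kuznetsov formula by Assing--Jana \cite{AJ}. We give a direct proof of the case that we need.

\begin{lemma}\label{howe}
If $\|\alpha_\pi\|\le T$, the $\psi_T$-Whittaker model of $\pi_\infty$ contains a vector $v$ with $|\pi(f_T)v(1)|\ge1/2$ and $\|v\|^2\ll T^{-N+\eps}$.
\end{lemma}

\begin{proof}
Parts (a) and (c) of Lemma \ref{whit} hold in this model too. Scale the spherical vector $W$ so that $\sup|W|\le2$ and $W(y)=1$ for some positive diagonal $y$. Part (a) with $X_1=E_{i,i+1}$ shows that $y_i\ll1$. So $\Ad(y^{-1})$ is bounded on lower triangular matrices, and $W_1=\pi(y)W$ satisfies (a) for lower triangular $X_1,\dots,X_j$. Fix $\varphi\in C_c^\infty(U)$ of mass one, and put
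\[ v=\int_U\varphi(u)\overline{\psi_T(u)}\,\pi(u)W_1\,du . \]
Then $v(1)=1$.

Consider the operators $T^{-1}\pi(X)$, for fixed $X$ in the Lie algebra, and $\pi(E)-d\psi_T(E)$, for fixed $E\in\operatorname{Lie}U$. To apply one of them to $v$, split $\Ad(u^{-1})X$ into its strictly upper and lower triangular parts, and integrate the former by parts. It follows that any fixed word in these operators sends $v$ to a finite sum of integrals of the same shape. In these, $\varphi$ stays in a bounded set, and $W_1$ is replaced by $T^{-j}\pi(X_1\cdots X_j)W_1$ with lower triangular $X_i$. All such vectors have sup norm $O(1)$ and Hilbert norm $O(T^{B_0})$, with $B_0=B_0(n)$. In particular $v(\exp X)=1+O(T\|X\|)$. This gives the first claim if the radius $c/T$ of $f_T$ is small enough.

Almost every point of $U_{n-1}\backslash\GL(n-1,\R)$ has a lower triangular representative $h$. The points for which row $k$ of $h-1$ is bounded by $T^{(n-k)\eps-1}$, for every $k$, have volume $O(T^{-N+O(\eps)})$. For any other point, let $k$ be the last row in which this bound fails, say at the entry $(k,i)$. Write $h=h'b$, where $h'$ has the first $k$ rows of $h$, the matrix $b$ has the others, and all remaining rows are those of the identity. Then $b=1+O(T^{(n-k-1)\eps-1})$. With $E=E_{i,k+1}$, left equivariance gives, for every smooth vector $v'$,
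\[ 2\pi\sqrt{-1}\,T(h_{ki}-\delta_{ki})\,v'(h)=\big(\pi(E)-d\psi_T(E)\big)v'(h)+\pi\big(\Ad(b^{-1})E-E\big)v'(h). \]
So $|v'(h)|\ll T^{-\eps}\sum|v''(h)|$, where $v''$ runs over the images of $v'$ under a fixed finite set of the above operators. After $A$ iterations, these points contribute $O(T^{2B_0-2A\eps})$ to $\|v\|^2$. Take $A$ large.
\end{proof}

\begin{thebibliography}{GSW25}
\bibitem[ABN]{ABN} E. Assing, V. Blomer, P. Nelson, \emph{Local analysis of the Kuznetsov formula and the density conjecture}, arXiv:2404.05561.
\bibitem[AJ]{AJ} E. Assing, S. Jana, \emph{On the spectral aspect density hypothesis and application}, arXiv:2504.12150.
\bibitem[Ba]{Ba} E. M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. 158 (2003).
\bibitem[Bl13]{Bl1} V. Blomer, \emph{Applications of the Kuznetsov formula on $\GL(3)$}, Invent. Math. 194 (2013).
\bibitem[Bl23]{Bl2} V. Blomer, \emph{Density theorems for $\GL(n)$}, Invent. Math. 232 (2023).
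\bibitem[BM]{BM} V. Blomer, S. H. Man, \emph{Bounds for Kloosterman sums on $\GL(n)$}, arXiv:2208.01295.
\bibitem[Br]{Br} R. Bruggeman, \emph{Fourier coefficients of cusp forms}, Invent. Math. 45 (1978).
\bibitem[Bru]{Bru} F. Brumley, \emph{Effective multiplicity one on $\GL_N$ and narrow zero-free regions for Rankin--Selberg L-functions}, Amer. J. Math. 128 (2006).
\bibitem[DR]{DR} R. Dabrowski, M. Reeder, \emph{Kloosterman sets in reductive groups}, J. Number Theory 73 (1998).
\bibitem[FM]{FM} T. Finis, J. Matz, \emph{On the asymptotics of Hecke operators for reductive groups}, Math. Ann. 380 (2021).
\bibitem[Fr]{Fr} S. Friedberg, \emph{Poincar\'e series for $\GL(n)$: Fourier expansion, Kloosterman sums, and algebreo-geometric estimates}, Math. Z. 196 (1987).
\bibitem[GK12]{GK1} D. Goldfeld, A. Kontorovich, \emph{On the determination of the Plancherel measure for Lebedev--Whittaker transforms on $\GL(n)$}, Acta Arith. 155 (2012).
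\bibitem[GK13]{GK2} D. Goldfeld, A. Kontorovich, \emph{On the $\GL(3)$ Kuznetsov formula with applications to symmetry types of families of L-functions}, in Automorphic Representations and L-functions, Tata Institute, 2013.
\bibitem[GMW]{GMW} D. Goldfeld, S. D. Miller, M. Woodbury, \emph{A template method for Fourier coefficients of Langlands Eisenstein series}, Riv. Mat. Univ. Parma 12 (2021).
\bibitem[GSW21]{GSW1} D. Goldfeld, E. Stade, M. Woodbury, \emph{An orthogonality relation for $\GL(4,\R)$}, Forum Math. Sigma 9 (2021).
\bibitem[GSW24]{GSW2} D. Goldfeld, E. Stade, M. Woodbury, \emph{The first coefficient of Langlands Eisenstein series for $\SL(n,\Z)$}, Acta Arith. (2024).
\bibitem[GSW25]{GSW} D. Goldfeld, E. Stade, M. Woodbury, \emph{An asymptotic orthogonality relation for $\GL(n,\R)$}, Algebra Number Theory 19 (2025), 2185--2260.
\bibitem[HR]{HR} J. Hoffstein, D. Ramakrishnan, \emph{Siegel zeros and cusp forms}, IMRN (1995).
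\bibitem[Ja]{Ja} S. Jana, \emph{Applications of analytic newvectors for $\GL(n)$}, Math. Ann. 380 (2021).
\bibitem[Li]{Li} X. Li, \emph{Upper bounds on L-functions at the edge of the critical strip}, IMRN (2010).
\bibitem[LRS]{LRS} W. Luo, Z. Rudnick, P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66 (1999).
\bibitem[MT]{MT} J. Matz, N. Templier, \emph{Sato--Tate equidistribution for families of Hecke--Maass forms on $\SL(n,\R)/\SO(n)$}, Algebra Number Theory 15 (2021).
\bibitem[Ne]{Ne} P. Nelson, \emph{Bounds for standard L-functions}, arXiv:2109.15230.
\bibitem[Sa]{Sa} P. Sarnak, \emph{Nonvanishing of L-functions on $\re(s)=1$}, in Contributions to Automorphic Forms, Geometry, and Number Theory, Johns Hopkins Univ. Press, 2004.
\bibitem[Sta]{St} E. Stade, \emph{Archimedean L-factors on $\GL(n)\times\GL(n)$ and generalized Barnes integrals}, Israel J. Math. 127 (2002).
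\bibitem[Ste]{Ste} G. Stevens, \emph{Poincar\'e series on $\GL(r)$ and Kloostermann sums}, Math. Ann. 277 (1987).
\bibitem[Wo]{Wo} T. A. Wong, \emph{A vertical Sato--Tate law for $\GL(4)$}, arXiv:2509.13256.
\bibitem[Zh]{Zh} F. Zhou, \emph{Weighted Sato--Tate vertical distribution of the Satake parameter of Maass forms on $\PGL(N)$}, Ramanujan J. 35 (2014).
\end{thebibliography}

\end{document}
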